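# Noether's conservation laws and regularity for scale-invariant curvature energies in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Rivière–Bernard conservation laws for Willmore surfaces to weak immersions of any dimension and codimension. The energy may be any $C^1$ curvature energy of critical order that is invariant under translations, rotations and dilations. If it is coercive at the flat plane, we deduce that every weak critical point is a $C^{1,\alpha}$ immersed submanifold. No convexity or polynomial structure is assumed. The result holds with a forcing term, in the optimal range of Sobolev exponents, and extends to Riemannian ambient spaces. It covers $\int|A|^n$, $\int|H|^n$ and the conformally invariant energy $\int|A^\circ|^n$ in all dimensions, odd or even. For $\int|H|^n$ we obtain the optimal regularity $C^{2,1/(n-1)}$.

## 1. Introduction

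### 1.1 Known results

Rivière [R] wrote the Willmore equation as a system of conservation laws and deduced that weak Willmore surfaces are smooth. Bernard [B] derived these laws from Noether's theorem, using translations, rotations and dilations, and allowed a forcing term. For smooth submanifolds, such identities also appear in the physics literature [ACG]. The difficulty is to obtain them for weak immersions, with estimates strong enough to give regularity.

- **Surfaces.** Mondino–Rivière [MoR] treated Riemannian ambient spaces, and Bernard–Wheeler–Wheeler [BWW] treated forcing terms. Kuwert–Lamm–Li [KLL] and Bernard–Rivière [BR] treated certain functions of $|H|^2$ or of $|A|^2$.
- **Dimension four.** Bernard–Lan–Martino–Rivière [BLMR] proved that weak critical points of $\int|dH|^2$ plus quartic contractions of $A$ are analytic.
- **Even dimensions.** The strongest result I know is due to Lan [L]. For $n=2k$, weak $W^{k+1,2}$ critical immersions into $\mathbb R^m$ of $\int|\nabla^{k-1}A|^2$ plus scale-invariant polynomial contractions of degree at least four are analytic in harmonic coordinates. The Noether potential is constructed there in the Sobolev–Lorentz space $W^{1-k,(2,\infty)}$.

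In dimension $n\ge3$, these theorems require even $n$, a polynomial integrand with quadratic principal part, a flat ambient space and no forcing. We remove all four restrictions.

### 1.2 Setting

Fix integers $1\le k<n<m$ and put
$$p=\frac nk,\qquad p'=\frac{n}{n-k}.$$
Let $(M^m,\bar g)$ be a smooth Riemannian manifold. All statements are local, so we work in oriented charts.

A *weak immersion* of an open set $U\subset\mathbb R^n$ is a map $\Phi\in W^{k+1,p}_{\rm loc}(U,M)$ whose induced metric $g$ and its inverse are locally bounded. For $p=2$ this is the class used in [MaR, BLMR, L]. Its tangent planes need not be continuous.

We write $A$ for the second fundamental form, $H=\operatorname{tr}A$, and $A^\circ$ for the trace-free part of $A$. The symbol $\nabla$ denotes the connection on normal-valued tensors.

Let $F(z_1,\dots,z_k)$ be a $C^1$ function of $z_j\in\mathbb R^{m-n}\otimes(\mathbb R^n)^{\otimes(j+1)}$. We call $F$ **admissible** if:

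- **(F1)** $F$ is invariant under $SO(n)\times SO(m-n)$;
- **(F2)** $F(tz_1,t^2z_2,\dots,t^kz_k)=t^nF(z)$ for $t>0$;
- **(F3)** for some $c>0$ and all $\varphi\in C_c^\infty(\mathbb R^n,\mathbb R^{m-n})$,
$$\int F(0,\dots,0,D^{k+1}\varphi)\ge c\int|D^{k+1}\varphi|^p .$$

Using components in positive orthonormal frames, set
$$\mathcal E_F(\Phi)=\int F(A,\nabla A,\dots,\nabla^{k-1}A)\,d\mathrm{vol}_g,\qquad \delta\mathcal E_F[\xi]=\frac d{dt}\Big|_{t=0}\mathcal E_F(\Phi+t\xi),\quad \xi\in C_c^\infty .$$

Give $\nabla^{j-1}A$ weight $j$. A *lower-order term* is the integral of a polynomial of weight less than $n$ in $A,\dots,\nabla^{k-1}A$, with coefficients depending smoothly on the point of $M$ and the oriented tangent plane. Area, total mean curvature and (locally) enclosed volume are examples.

The following integrands are admissible.

1. For $k=1$: $|A|^n$, $|H|^n$, $|A^\circ|^n$, and every invariant $n$-homogeneous $C^1$ function of $A$ that is positive for $A\ne0$, convex or not.
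2. For any $k$: $|\nabla^{k-1}A|^p$, $|\nabla^{k-1}H|^p$ and $\sum_{j=1}^k|\nabla^{j-1}A|^{n/j}$. For $n=2k$ the last is the energy of Martino–Rivière [MaR], which is not polynomial when $n\ge6$.
3. The integrands of [R, BLMR, L].

For the examples involving $H$ or $A^\circ$, (F3) follows from the Calderón–Zygmund inequality and the identity $\operatorname{div}\operatorname{div}(D^2\varphi)^\circ=(1-\frac1n)\Delta^2\varphi$.

### 1.3 Results

First let $M=\mathbb R^m$ and $P=d\Phi$. Then $\mathcal E_F=\int\mathcal L(P,DP,\dots,D^kP)\,dx$, with $\mathcal L$ written out in Section 3. Put $\sigma_j=\partial\mathcal L/\partial(D^jP)$, which lies in $L^{n/(n-j)}_{\rm loc}$. Define the stress $T$ and the moments $\mu_j$ by
$$\langle T,Z\rangle=\sum_{j=0}^k\int\sigma_j\cdot D^jZ,\qquad \sum_{j=0}^k\sigma_j\cdot D^j(\Omega P)=\sum_{j=0}^k\mu_j\cdot D^j\Omega. \tag{1.1}$$
Here $Z$ is an $\mathbb R^m$-valued 1-form, $\Omega$ is a field of $m\times m$ matrices, and the second identity is Leibniz's rule. Let $B=B_1\subset\mathbb R^n$.

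**Theorem A (conservation laws).** *Let $F\in C^1$ satisfy (F1) and (F2). Let $\Phi$ be a weak immersion of a neighbourhood of $\overline B$ into $\mathbb R^m$. Suppose that $\delta\mathcal E_F[\xi]=\int G\cdot D^{k+1}\xi$ on $B$, where $G\in L^s(B)$ and $p'<s<\infty$.*

*Then there is an $\mathbb R^m$-valued 2-form $\mathbf L\in W^{1-k,p'}(B_{3/4})$ such that*
$$\|\mathbf L\|_{W^{1-k,p'}}\le C\Sigma,\qquad \Sigma:=\sum_{j=0}^k\|\sigma_j\|_{L^{n/(n-j)}(B)}+\|G\|_{L^s(B)}, \tag{1.2}$$
$$\langle T,Z\rangle=\langle\mathbf L,dZ\rangle+\int G\cdot D^kZ, \tag{1.3}$$
$$\sum_{j=1}^k\int\mu_j\cdot D^j\Omega=\langle\mathbf L,d(\Omega P)\rangle+\int G\cdot D^k(\Omega P). \tag{1.4}$$
*These identities hold for all $Z\in W^{k,p}\cap L^\infty$ and all $\Omega\in W^{k,p}$ with values in $\mathfrak{so}(m)\oplus\mathbb RI$, both compactly supported in $B_{3/4}$. The field $\Omega$ need not be bounded.*

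For the Willmore energy, (1.3) is the integrated translation law of [B], and (1.4) gives its rotation and dilation laws.

**Theorem B (regularity).** *Let $F$ be admissible. If $M$ is not Euclidean space, assume also that $DF$ is locally Hölder continuous. Let $\Phi$ be a weak immersion with*
$$\delta\mathcal E_F\in W^{-k-1,s}_{\rm loc}\quad\text{for some }s>p'.$$
*This holds in particular for critical points of $\mathcal E_F$ plus a lower-order term.*

*Then near each point there are a chart of $M$, an $\alpha>0$ and a bi-Lipschitz change of variables $\Psi\in W^{k+1,p}$ such that*
$$\Phi\circ\Psi^{-1}(y)=(y,u(y)),\qquad u\in C^{1,\alpha}\cap W^{k+1,p}.$$
*For every admissible $F$, the conclusion fails for $s=p'$.*

**Theorem C (higher regularity).** *Let $u$ be the graph function of Theorem B.*

1. *Let $n=2k$, let $F$ be an admissible polynomial, and let $\Phi$ be critical for $\mathcal E_F$ plus a lower-order term, in any $M$. Then $u$ is smooth. It is analytic if the data are analytic.*
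2. *Let $n\ge3$, $k=1$, and let $\Phi$ be critical for $\int|H|^n$ in $\mathbb R^m$. Then $u\in C^{2,1/(n-1)}_{\rm loc}$. This exponent is optimal.*

Part 1 recovers the regularity theorems of [BLMR, L], since harmonic coordinates of an analytic metric are analytic. It extends them to curved ambient spaces and to all coercive principal parts.

**Method.** We do not generalize the second-order system for the potentials $(S,\vec R)$ of [R, B]. Instead we test (1.4) with an approximate primitive of $[d\Pi,\Pi]$, where $\Pi$ is the projection onto the tangent plane. This commutator is the Noether current used for harmonic maps into homogeneous spaces [H, TW]. Since
$$[d\Pi,\Pi]\wedge d\Phi=0,$$
the potential $\mathbf L$ drops out to leading order, and what remains is essentially the energy. This gives a hole-filling inequality with no special choice of coordinates.

## 2. Tools

Put
$$[f]_S=\sum_{j=1}^k\|D^jf\|_{L^{n/j}(S)}.$$
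This quantity is scale invariant, and $[f]_B\le C\|f\|_{W^{k,p}(B)}$. The space $W^{k,p}\cap L^\infty$ is an algebra and is stable under composition with smooth functions. On $B$, the Leibniz rule and the Sobolev and Hölder inequalities give
$$\|fb\|_{W^{k-1,p}}+\|fb\|_{W^{k,t}}\le C_t\|f\|_{W^{k,p}}\|b\|_{W^{k,p}}\qquad(1\le t<p), \tag{2.1}$$
$$\|D^{k-1}(bf)-bD^{k-1}f\|_p\le C[b]_B\|f\|_{W^{k-1,p}}. \tag{2.2}$$

We use the Bogovskiĭ operator $\mathcal B$ on differential forms supported in $\overline B$ [CM, §3]. It lowers the degree by one and is bounded from $W^{l,p}(\mathbb R^n)$ to $W^{l+1,p}(\mathbb R^n)$ for every $l\in\mathbb Z$. It preserves the property of being supported in $\overline B_r$, for $\frac12\le r\le1$. For 1-forms,
$$Z=d\mathcal BZ+\mathcal B\,dZ. \tag{2.3}$$

**Lemma 1.** *Let $b\in W^{k,p}\cap L^\infty(B)$, and let $v\in W^{k,p}$ be supported in $\overline B_{1/2}$. Then there is $w\in W^{k,p}$, supported in $\overline B_{1/2}$, with*
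$$\|D^kw-bD^kv\|_p\le C[b]_B\|v\|_{W^{k,p}}.$$

*Proof.* Let $w=\mathcal B(b\,dv)$, so that $dw=b\,dv-\mathcal B(db\wedge dv)$. By (2.2), it suffices to show
$$\|db\wedge dv\|_{W^{k-2,p}}\le C[b]_B\|v\|_{W^{k,p}}.$$
For $k\ge2$, use Leibniz's rule and Hölder's inequality. For $k=1$ and $n\ge3$, use $L^{n/2}\subset W^{-1,n}$. For $k=1$ and $n=2$, this is Wente's inequality [W]. ∎

The next lemma is an estimate of Bourgain–Brezis type. For $k=1$ it is due to Bourgain–Brezis [BB]. Its homogeneous version for all critical exponents appears in the recent preprint [DDSWY]; see also [Ar]. We give a short direct proof. The dyadic inequality (2.6) is a variant of one due to Stolyarov [S].

**Lemma 2.** *If $f\in L^1(\mathbb R^n,\mathbb R^n)$ has compact support, then*
$$\|f\|_{W^{-k,p'}}\le C\big(\|f\|_1+\|\operatorname{div}f\|_{W^{-k-1,p'}}\big).$$

*Proof.* By mollification and homogeneity, assume that $f$ is smooth and that $\mathfrak m=|f|\,dy$ has mass 1. Put $q=p'$ and $h=\operatorname{div}f$. Fix $\phi\in C_c^\infty(B)$ with $\int\phi=1$, and let $\phi_t=t^{-n}\phi(\cdot/t)$ for $t\in\{1,\frac12,\frac14,\dots\}$.

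For $l>0$, the characterization of $W^{-l,q}=F^{-l}_{q,2}$ by local means [T, §1.4] gives
$$\Big\|\Big(\sum_t|t^l\phi_t*v|^2\Big)^{1/2}\Big\|_q\simeq\|v\|_{W^{-l,q}}. \tag{2.4}$$
No moment condition is needed, because the smoothness is negative. The bound $\lesssim$ holds for any test function in place of $\phi$, since any test function is a difference of two with nonzero integral.

Define
$$\beta(x,t)=\min_a\int_{B_t(x)}\frac{|y-a|}t\,d\mathfrak m(y)\le1.$$
The minimum is attained at some $a\in\overline B_t(x)$. Integrate $f$ against
$$\nabla_y\big[(y_i-a_i)\phi_t(x-y)\big]=e_i\phi_t(x-y)-\frac{y_i-a_i}{t}(\nabla\phi)_t(x-y).$$
On the left, integrate by parts and write $y_i-a_i=(x_i-a_i)-(x_i-y_i)$. With $\phi^i(x)=x_i\phi(x)$, this gives
$$|\phi_t*f_i(x)|\le t|\phi_t*h(x)|+t|\phi^i_t*h(x)|+Ct^{-n}\beta(x,t).$$
By (2.4) and $n-k=n/q$, it remains to prove
$$\Big\|\sum_tt^{-n/q}\beta(\cdot,t)\Big\|_q\le C. \tag{2.5}$$

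Fix $1<\tau<\min(q,2)$. For a cube $Q$ of side $\ell$, put $\beta_Q=\min_a\int_Q\ell^{-1}|y-a|\,d\mathfrak m$. We claim that in any dyadic lattice
$$\sum_Q\beta_Q^\tau\le C. \tag{2.6}$$
Cubes of zero mass contribute nothing. For the others, $\beta_Q\le C\mathfrak m(Q)$, and we may also bound the minimum by the $\mathfrak m$-average over $a\in Q$. Hence
$$\beta_Q^\tau\le C\,\mathfrak m(Q)^{\tau-2}\iint_{Q\times Q}\frac{|y-z|}\ell\,d\mathfrak m(z)\,d\mathfrak m(y).$$
Let $M_j(y)$ be the mass of the cube of side $2^{-j}$ containing $y$. It is nonincreasing in $j$, and positive for $\mathfrak m$-almost every $y$. Therefore
$$\begin{aligned}\sum_Q\beta_Q^\tau&\le C\int\sum_jM_j^{\tau-2}\sum_{i\ge j}2^{j-i}(M_i-M_{i+1})\,d\mathfrak m\\&\le C\int\sum_iM_i^{\tau-2}(M_i-M_{i+1})\,d\mathfrak m\le C\int_0^1x^{\tau-2}dx.\end{aligned}$$
This proves (2.6).

Every ball $B_t(x)$ lies in a cube $Q$ of side $8t$ from one of the $2^n$ dyadic lattices
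$$\big\{2^{-j}\big([0,1)^n+l+(-1)^ja\big):j\in\mathbb Z,\ l\in\mathbb Z^n\big\},\qquad a\in\{0,\tfrac13\}^n.$$
For this cube, $\beta(x,t)\le8\beta_Q$. By (2.6), the function $\Xi=\sum_tt^{-n}\beta(\cdot,t)^\tau$ satisfies $\|\Xi\|_1\le C$. Summing two geometric series gives
$$\sum_tt^{-n/q}\beta(\cdot,t)\le\sum_tt^{-n/q}\min\{1,(t^n\Xi)^{1/\tau}\}\le C\,\Xi^{1/q}.$$
This proves (2.5). ∎

## 3. The conservation laws

To treat curved ambient spaces later, we allow 1-forms that are not closed. Fix $\Lambda\ge1$ and the compact set
$$K=\{Q\in\mathbb R^{m\times n}:\Lambda^{-1}|x|\le|Qx|\le\Lambda|x|\text{ for all }x\}.$$
Let $P=P_l\,dx^l\in W^{k,p}(B)$ take values in $K$. Put
$$P^\dagger=(P^TP)^{-1}P^T,\qquad \Pi=PP^\dagger,\qquad\Pi^\perp=I-\Pi,\qquad\Gamma_{il}^r=(P^\dagger\partial_iP_l)^r.$$
Define normal-valued tensors by
$$A^{(1)}_{il}=\Pi^\perp\partial_iP_l=(\partial_i\Pi)P_l,\qquad A^{(j+1)}_{il_0\dots l_j}=\Pi^\perp\partial_iA^{(j)}_{l_0\dots l_j}-\sum_{a=0}^j\Gamma^r_{il_a}A^{(j)}_{l_0\dots r\dots l_j}. \tag{3.1}$$
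If $P=d\Phi$, then $A^{(j)}=\nabla^{j-1}A$.

For $\mathbb R^m$-valued $(j+1)$-linear forms $z_j$ on $\mathbb R^n$, set
$$\mathcal F(P,z)=\sqrt{\det P^TP}\;F(\hat z),\qquad \hat z_j=\big(\nu_a\cdot z_j(e_{i_0},\dots,e_{i_j})\big).$$
Here $(e_i)$ is a positive basis of $\mathbb R^n$ and $(Pe_i,\nu_a)$ is a positive orthonormal basis of $\mathbb R^m$. By (F1), $\mathcal F$ is well defined. It is $C^1$, since the bases can locally be chosen smoothly in $P$. The Lagrangian is
$$\mathcal L[P]=\mathcal F(P,A^{(1)},\dots,A^{(k)}).$$
For constant $R\in SO(m)$ and $t>0$ we have $A^{(j)}[tRP]=tRA^{(j)}[P]$. So (F1) and (F2) give
$$\mathcal L[tRP]=\mathcal L[P]. \tag{3.2}$$

Define $\sigma_j$, $T$ and $\mu_j$ as in (1.1). Write $\mathcal P_l$ for any polynomial of weight $l$ in the derivatives of $P$, where $D^jP$ has weight $j$ and the coefficients are smooth in $P$. Write $\star$ for a bilinear contraction.

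By induction, $A^{(j)}$ is a $\mathcal P_j$ whose only term containing $D^jP$ is $\Pi^\perp D^jP$. Since $\Pi^\perp\partial A^{(j)}=\partial A^{(j)}+(\partial\Pi)A^{(j)}$, induction also gives
$$A^{(j)}=(D^j\Pi)P+\sum_{1\le i<j}\mathcal P_{j-i}\star D^i\Pi. \tag{3.3}$$

Let $N=\sum_j|A^{(j)}|^{1/j}$. Homogeneity gives $|\mathcal F_P|\le CN^n$ and $|\mathcal F_{z_j}|\le CN^{n-j}$. Also, $\mathcal F$ depends only on the normal part of $z$. Hence
$$\sigma_k\cdot D^kZ=\mathcal F_{z_k}\cdot D^kZ,\qquad|\sigma_i|\le CN^{n-i}+C\sum_{j>i}N^{n-j}|\mathcal P_{j-i}|. \tag{3.4}$$
We identify $\sigma_k$ with $\mathcal F_{z_k}$.

In particular $\sigma_i\in L^{n/(n-i)}$. By dominated convergence, $\langle T,Z\rangle$ is the derivative of $\int\mathcal L$ in the direction $Z$, for every compactly supported $Z\in W^{k,p}\cap L^\infty$. It is also the limit of its values on the mollifications of $Z$.

Theorem A is the case $P=d\Phi$ of the following statement.

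**Proposition 3.** *Suppose that $dP\in W^{k,p}(B)$, that $G\in L^s(B)$ with $p'<s<\infty$, and that*
$$\langle T,d\psi\rangle=\int G\cdot D^kd\psi\qquad\text{for all }\psi\in C_c^\infty(B,\mathbb R^m). \tag{3.5}$$
*Then the conclusions of Theorem A hold.*

*Proof.* Take $\zeta\in C_c^\infty(B)$ equal to 1 on $B_{3/4}$. For $\psi\in C_c^\infty(\mathbb R^n,\mathbb R^m)$, equation (3.5) gives
$$\int\zeta\sigma_0\cdot d\psi=\int G\cdot D^kd(\zeta\psi)-\sum_{j\ge1}\int\sigma_j\cdot D^jd(\zeta\psi)-\int\sigma_0\cdot\psi\,d\zeta .$$
By the Sobolev embeddings, including $W^{k+1,p}\subset L^\infty$, this is bounded by $C\Sigma\|\psi\|_{W^{k+1,p}}$. Apply Lemma 2 to each row of $\zeta\sigma_0$. Together with Hölder's inequality for the terms $j\ge1$, this yields
$$|\langle T,Z\rangle|\le C\Sigma\|Z\|_{W^{k,p}}\qquad\text{for }Z\in C_c^\infty(B_{3/4}).$$

For 2-forms $\omega\in C_c^\infty(B_{3/4})$, define
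$$\langle\mathbf L,\omega\rangle=\langle T,\mathcal B\omega\rangle-\int G\cdot D^k\mathcal B\omega .$$
Then (1.2) holds. Identity (1.3) follows from (2.3) and (3.5) for smooth $Z$, and by mollification in general.

Now let $\Omega$ be smooth and take $Z=\Omega P$ in (1.3). Differentiating (3.2) shows that
$$\mu_0\cdot\Omega=\sum_j\sigma_j\cdot\Omega D^jP=0$$
pointwise. This gives (1.4). By (2.1), (2.2) and $d(\Omega P)=d\Omega\wedge P+\Omega\,dP$, every term of (1.4) is continuous in $\Omega\in W^{k,p}$. Density completes the proof. ∎

## 4. The annulus inequality

Let $S=B\setminus\overline B_{1/4}$.

**Proposition 4.** *Let $F$ be admissible. There are $\varepsilon>0$ and $C$, depending only on $F,n,m,k,\Lambda,s$, with the following property. If the hypotheses of Proposition 3 hold and $[P]_B\le\varepsilon$, then*
$$[\Pi]_B\le C\Big([\Pi]_S+\|dP\|_{W^{k,p}(B)}+\|G\|_{L^s(B)}^{1/(p-1)}\Big).$$

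*Proof.* All constants below are independent of $\varepsilon\le1$. Put
$$E=[\Pi]_B\le C\varepsilon,\qquad\kappa=\|dP\|_{W^{k,p}},\qquad\rho=[\Pi]_S+\kappa+\varepsilon E,\qquad X=A^{(k)}.$$
We may assume $\kappa\le E$ and $\|G\|_s\le E^{p-1}$, since otherwise there is nothing to prove. Then $\rho\le3E$. Write $Y\approx Y'$ if $\|Y-Y'\|_{L^p(B)}\le C\rho$.

By (3.3), $\|A^{(j)}\|_{n/j}\le CE$, so $\|N\|_n\le CE^{1/k}$. Then (3.4), (1.1) and (1.2) give
$$\|\sigma_k\|_{p'}+\|\mathbf L\|_{W^{1-k,p'}}\le CE^{p-1},\qquad\|\sigma_j\|_{\frac n{n-j}}+\|\mu_j\|_{\frac n{n-j}}\le C\varepsilon^{1/k}E^{p-1}\quad(j<k). \tag{4.1}$$
Moreover, $\mu_k\cdot D^k\Omega=\sigma_k\cdot(D^k\Omega)P$.

**Step 1: localization.** Choose $\eta\in C_c^\infty(B_{1/2})$ equal to 1 on $B_{1/4}$. Let $v=\eta(\Pi-\Pi_S)$, where $\Pi_S$ is the mean of $\Pi$ over $S$. Poincaré's inequality on $S$ gives $[\Pi-v]_B\le C[\Pi]_S$. Since $v$ has compact support, it follows that
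$$\|v\|_{W^{k,p}}\le CE,\qquad D^kv\approx D^k\Pi,\qquad E\le C\|D^k\Pi\|_p+C\rho .$$

Let $I$ and $J$ be strings of $k$ and $k-1$ indices. Then
$$X_{Il}\approx(\partial_I\Pi)P_l\approx(\partial_Iv)P_l,\qquad\Pi X=0,\qquad X_{Jil}\approx X_{Jli}. \tag{4.2}$$
The first relation is (3.3), and the second holds by construction. For the third, apply $\partial_J$ to
$$(\partial_i\Pi)P_l-(\partial_l\Pi)P_i=\Pi^\perp(\partial_iP_l-\partial_lP_i)$$
and use (2.1) and (2.2).

Differentiating $\Pi^2=\Pi$ gives $D^k\Pi\approx(D^k\Pi)\Pi+((D^k\Pi)\Pi)^T$. Also $(D^k\Pi)\Pi\approx XP^\dagger$. Therefore
$$E\le C\|X\|_p+C\rho. \tag{4.3}$$

**Step 2: testing the rotation law.** Lemma 1, applied entrywise, gives a matrix field $w$ supported in $\overline B_{1/2}$ with $D^kw\approx(D^kv)\Pi$. Put $\Omega=w-w^T$. Since $v$ is symmetric,
$$D^k\Omega\approx(D^kv)\Pi-\Pi D^kv,\qquad\|\Omega\|_{W^{k,p}}\le CE.$$
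By (4.2),
$$(\partial_I\Omega)P_l\approx\Pi^\perp(\partial_Iv)P_l\approx X_{Il}.$$

The last relation in (4.2), together with (2.2), now gives $D^{k-1}(d\Omega\wedge P)\approx0$. This form has compact support, so its full $W^{k-1,p}$ norm is at most $C\rho$. By (2.1), $\|\Omega\,dP\|_{W^{k-1,p}}\le C\kappa$. Thus
$$\|d(\Omega P)\|_{W^{k-1,p}}\le C\rho .$$
Since $s'<p$, (2.1) also gives $\|\Omega P\|_{W^{k,s'}}\le CE$. Inserting $\Omega$ in (1.4) and using (4.1), we obtain
$$\Big|\int_B\sigma_k\cdot X\Big|\le CE^{p-1}\rho+C\varepsilon^{1/k}E^p+C\|G\|_sE. \tag{4.4}$$

**Step 3: a Gårding inequality.** Let $f(Q,Y)=\mathcal F(Q,0,\dots,0,Y)$, which is positively $p$-homogeneous in $Y$. By (F3) and a linear change of variables, there is $c_1>0$ such that the function $\tilde f(Q,Y)=f(Q,Y)-2c_1|\Pi_Q^\perp Y|^p$ satisfies
$$\int\tilde f(Q,D^{k+1}\varphi)\ge0 \tag{4.5}$$
for all constant $Q\in K$ and all compactly supported $\varphi\in W^{k+1,p}(\mathbb R^n,\mathbb R^m)$.

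Since $P$ may be discontinuous, we freeze coefficients with a partition of unity on $K$. Choose finitely many smooth functions $\chi_a\ge0$ and points $Q_a\in K$ such that $\sum_a\chi_a^p=1$ on $K$ and
$$|\tilde f(Q,Y)-\tilde f(Q_a,Y)|\le c_1|Y|^p\qquad\text{for }Q\in K\cap\operatorname{supp}\chi_a .$$
This choice depends only on $F$ and $K$.

Fix $a$. Lemma 1, with multipliers the entries of $\chi_a(P)P_l$, gives a 1-form $\omega=\omega_l\,dx^l$ supported in $\overline B_{1/2}$ with
$$\partial_I\omega_l\approx\chi_a(P)(\partial_Iv)P_l\approx\chi_a(P)X_{Il}.$$
By (4.2), $\|d\omega\|_{W^{k-1,p}}\le C\rho$. So by (2.3), the function $\varphi_a=\mathcal B\omega$ satisfies $D^{k+1}\varphi_a\approx\chi_a(P)X$.

We have $|\tilde f(Q,Y)-\tilde f(Q,Y')|\le C(|Y|+|Y'|)^{p-1}|Y-Y'|$. Hence (4.5) yields
$$\int_B\tilde f(Q_a,\chi_a(P)X)\ge-CE^{p-1}\rho .$$
Sum over $a$, using $\tilde f(P,X)=\sum_a\tilde f(P,\chi_a(P)X)$ and $\Pi^\perp X=X$. This gives
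$$\int_Bf(P,X)\ge c_1\|X\|_p^p-CE^{p-1}\rho. \tag{4.6}$$

**Step 4: conclusion.** The function $\mathcal F_{z_k}(Q,z)\cdot z_k-pf(Q,z_k)$ is continuous and has the homogeneity (F2). By Euler's identity it vanishes when $z_1=\dots=z_{k-1}=0$. By compactness, its absolute value is at most
$$c_1|z_k|^p+C\sum_{j<k}|z_j|^{n/j}.$$
For $j<k$ we have $\int_B|A^{(j)}|^{n/j}\le CE^{n/j}\le C\varepsilon^{1/k}E^p$. Thus (4.6) gives
$$\int_B\sigma_k\cdot X\ge(p-1)c_1\|X\|_p^p-CE^{p-1}\rho-C\varepsilon^{1/k}E^p.$$
Combining this with (4.3) and (4.4),
$$E^p\le CE^{p-1}([\Pi]_S+\kappa)+C\|G\|_sE+C\varepsilon^{1/k}E^p.$$
For small $\varepsilon$ the last term is absorbed, and the proposition follows. ∎

## 5. Proof of Theorem B

### Step 1: reduction to (3.5)

Work on a small ball whose image is relatively compact in a chart. Write $\bar g=\Theta^T\Theta$ with $\Theta$ smooth and $\det\Theta>0$, and put $P=\Theta(\Phi)\,d\Phi$. Then $P\in W^{k,p}$ takes values in $K$ for some $\Lambda$. The form $dP=d(\Theta(\Phi))\wedge d\Phi$ is a smooth function of $(\Phi,P)$, so $dP\in W^{k,p}\cap L^\infty$.

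Let $\mathcal N=1+\sum_{j=1}^k|D^jP|^{1/j}$, which lies in $L^n$. Call a $C^1$ function $\mathcal R(\Phi,P,\dots,D^kP)$ *subcritical* if, for some $\theta\in(0,1)$ and locally uniformly in $(\Phi,P)$,
$$|\mathcal R|+|\partial_\Phi\mathcal R|\le C\mathcal N^{n-\theta},\qquad|\partial\mathcal R/\partial(D^jP)|\le C\mathcal N^{n-j-\theta}\quad(0\le j\le k).$$

We claim that the Lagrangian of $\mathcal E_F$ is $\mathcal L[P]+\mathcal R$ with $\mathcal R$ subcritical. In Euclidean space, take $\Theta=I$ and $\mathcal R=0$.

In general, the ambient connection in the orthonormal frame defined by $\Theta$ has the form $\partial_i+\gamma_i(\Phi,P)$, with $\gamma_i$ smooth. Substituting it in (3.1) gives $\nabla^{j-1}A=A^{(j)}+\mathcal Q_j$. Here $\mathcal Q_j$ is a polynomial of weight at most $j-1$, with coefficients smooth in $(\Phi,P)$. Thus
$$\mathcal R=\mathcal F(P,z+\mathcal Q)-\mathcal F(P,z),\qquad z=(A^{(1)},\dots,A^{(k)}).$$
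After the rescaling $z_j\mapsto\mathcal N^{-j}z_j$, the two arguments are bounded and differ by $O(\mathcal N^{-1})$. By homogeneity and the Hölder continuity of $DF$, the two values of $\mathcal F_{z_j}$ differ by $O(\mathcal N^{n-j-\theta})$. Those of $\mathcal F$ and of $\mathcal F_P$ differ by $O(\mathcal N^{n-\theta})$. The chain rule now proves the claim.

The Lagrangian of a lower-order term is a polynomial of weight at most $n-1$, so it is subcritical too.

Choose $t$ with $\max\{s',n/(k+\theta)\}\le t<p$. Then $W^{k+1,t}$ is an algebra embedded in $W^{k,p}\cap L^\infty$. By mollification, the first variation and the hypothesis on it extend to compactly supported $\xi\in W^{k+1,p}\cap W^{1,\infty}$.

Write $\psi=\Theta(\Phi)\xi$. The $W^{k+1,t}$ norms of $\xi$ and $\psi$ are comparable, and the variation of $P$ is
$$\delta P=d\psi+c(\Phi,P)\psi$$
with $c$ smooth. Since $W^{k-j,t}\subset L^{n/(j+\theta)}$, Hölder's inequality bounds the variation of any subcritical integral by $C\|\psi\|_{W^{k+1,t}}$. This proves the assertion in Theorem B about lower-order terms.

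Furthermore,
$$\langle T,d\psi\rangle=\delta\mathcal E_F[\xi]-\langle T,c\psi\rangle-\delta\!\int\mathcal R,$$
and $|\langle T,c\psi\rangle|\le C\|\psi\|_{W^{k,p}\cap L^\infty}$. Hence $|\langle T,d\psi\rangle|\le C\|D^{k+1}\psi\|_t$ for test functions $\psi$. By Hahn–Banach, (3.5) holds on our ball with some $G\in L^{t'}$. We rename $t'$ as $s$.

### Step 2: decay

Shrink the ball so that $[P]\le\varepsilon$ on it. For a ball $B_r(x)$ inside it, the rescaled field $P(x+r\,\cdot)$ satisfies (3.5) on $B$ with datum $r^{n-k}G(x+r\,\cdot)$. The $L^s$ norm of this datum is at most $Cr^{n/p'-n/s}$. The exterior derivative of the rescaled field has $W^{k,p}$ norm at most $Cr$.

Put $e(r)=[\Pi]_{B_r(x)}$. Proposition 4 gives, for some $\gamma>0$ and $C_1\ge1$,
$$e(r)\le C_1[\Pi]_{B_r(x)\setminus B_{r/4}(x)}+C_1r^\gamma .$$

We now fill the hole, as in Widman's method. Suppose $e(r)\ge2C_1r^\gamma$. Then for some $j$, the $L^{n/j}$ norm of $D^j\Pi$ on the annulus is at least $c\,e(r)$, where $c=1/(2kC_1)$. Let $a$ and $a'$ be its norms on $B_r(x)$ and $B_{r/4}(x)$. Then
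$$(c\,e(r))^{n/j}\le a^{n/j}-a'^{\,n/j}\le n\,e(r)^{n/j-1}(a-a').$$
So in all cases
$$e(r/4)\le(1-c^n/n)\,e(r)+2C_1r^\gamma .$$
Iteration gives $\alpha\in(0,1)$ with
$$[\Pi]_{B_r(x)}\le Cr^\alpha \tag{5.1}$$
locally uniformly in $x$. By Morrey's Dirichlet growth theorem, $\Pi\in C^{0,\alpha}_{\rm loc}$.

### Step 3: the graph

The tangent plane in the chart is $\Theta(\Phi)^{-1}\operatorname{im}\Pi$, so it is Hölder continuous. After a linear change of chart, it equals $\mathbb R^n\times\{0\}$ at a given point $x_0$. Write $\Phi=(\Psi,\Phi'')$.

Near $x_0$ we have $D\Phi''=V\,D\Psi$, where $V$ is a smooth function of $(\Phi,\Pi)$. In particular, $|D\Psi\,\xi|\ge c|\xi|$ almost everywhere, for all $\xi\in\mathbb R^n$.

For $x,y$ near $x_0$, let $B'=B_{2|x-y|}(x)$, and let $\bar Q$ be the mean of $D\Psi$ on $B'$. By the Sobolev–Poincaré inequality,
$$\Big(\frac1{|B'|}\int_{B'}|D\Psi-\bar Q|^{2n}\Big)^{1/2n}\le C\|D^2\Psi\|_{L^n(B')}.$$
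The right side tends to 0 as $x,y\to x_0$. Hence, for $x,y$ close to $x_0$, we have $|\bar Q\xi|\ge\frac c2|\xi|$, and Morrey's inequality gives
$$|\Psi(x)-\Psi(y)-\bar Q(x-y)|\le\tfrac c4|x-y|.$$
So $\Psi$ is bi-Lipschitz near $x_0$. Its image is open by invariance of domain. After reflecting coordinates, we may assume that it preserves orientation.

Put $u=\Phi''\circ\Psi^{-1}$. Then $Du=V\circ\Psi^{-1}\in C^{0,\alpha}$. Repeated use of the chain rule for bi-Lipschitz maps gives
$$D^{j+1}u=\Big(\sum_{i=1}^j\mathcal P_{j-i}\star D^iV\Big)\circ\Psi^{-1}\qquad(1\le j\le k),$$
where the polynomials $\mathcal P_l$ are now formed from $D\Psi$. Since $[\Phi]_{B_r}\le Cr$, (5.1) gives $[V]_{B_r}\le Cr^\alpha$. Therefore $u\in W^{k+1,p}$, and
$$[Du]_{B_r(y)}\le Cr^\alpha \tag{5.2}$$
locally uniformly in $y$.

### Step 4: failure for $s=p'$

On $B_{1/10}$ let $\ell=\log(1/|x|)$, and define
$$u=x_1\sin\log\ell,\qquad\Phi=(x,u,0,\dots,0).$$
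Then $Du=e_1\sin\log\ell+O(\ell^{-1})$, and $|D^{j+1}u|\le C|x|^{-j}\ell^{-1}$ for $j\ge1$. So $\Phi$ is a weak immersion whose tangent plane has no limit at 0.

By (3.4), $|\sigma_0|\le C|x|^{-n}\ell^{-p}$. Let $I_k$ denote the Riesz potential of order $k$. Splitting its integral into the regions $|y|<|x|/2$, $|y|>2|x|$ and the remainder gives
$$I_k|\sigma_0|\le C|x|^{k-n}\ell^{1-p}\quad\text{on }B_{1/10}.$$
This function is in $L^{p'}$, because $(p-1)p'=p>1$.

Test functions satisfy $|Z|\le CI_k|D^kZ|$, so $\sigma_0\in W^{-k,p'}$. The other terms of $T$ lie in $W^{-k,p'}$ by Sobolev's inequality. Thus $\delta\mathcal E_F=-\operatorname{div}T\in W^{-k-1,p'}$. ∎

## 6. Proof of Theorem C

If $\Phi$ is critical, so is the graph $(y,u(y))$. Indeed, a test field $\xi$ pulls back to the allowed variation $\xi\circ\Psi\in W^{k+1,p}\cap W^{1,\infty}$, and the corresponding energies agree by the chain rule.

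From now on let $\mathcal N=1+\sum_{j=1}^k|D^{j+1}u|^{1/j}$. By (5.2), on a small ball $U$ we have $\int_{B_r\cap U}\mathcal N^n\le Cr^\alpha$ for all balls $B_r$. The next lemma is the argument of Hedberg and Adams [Ad].

**Lemma 5.** *There is $\lambda\in(1,1+\frac1n]$, depending only on $n$ and $\alpha$, with the following property. Let $U'\subset U$ be a ball and suppose $\mathcal N\in L^t(U')$ with $t\ge n$. Then for all integers $1\le a<w\le n$,*
$$I_a(1_{U'}\mathcal N^w)\in L^{\lambda t/(w-a)}(U').$$

*Proof.* Put $h=1_{U'}\mathcal N^w$ and $\tau=1-\alpha/n$. Then $w\tau>a$, and Hölder's inequality gives $\int_{B_r}h\le Cr^{n-w\tau}$. With $\mathcal M$ the maximal operator, it follows that $I_ah\le C(r^a\mathcal Mh+r^{a-w\tau})$ for every $r>0$. Optimizing in $r$,
$$I_ah\le C(\mathcal Mh)^{1-a/(w\tau)}.$$
Since $\mathcal Mh$ is in weak $L^{t/w}$, the function $I_ah$ is in weak $L^{t/(w-a/\tau)}$. Choose $\lambda$ smaller than each of the finitely many ratios $(w-a)/(w-a/\tau)>1$. ∎

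### Part 1

The graph Lagrangian is a polynomial of weight at most $n=2k$ in $D^2u,\dots,D^{k+1}u$, where $D^{j+1}u$ has weight $j$. Its coefficients are smooth in $(y,u,Du)$. The Euler–Lagrange system is therefore
$$\int a(y,u,Du)[D^{k+1}u,D^{k+1}\varphi]=\int b\cdot\varphi+\sum_{j=0}^k\int b_j\cdot D^{j+1}\varphi . \tag{6.1}$$
Here $b$ and $b_j$ are polynomials of weight at most $n$ and $n-j$ respectively, and $b_k$ does not contain $D^{k+1}u$.

The leading form is $a[Y,Y]=2f(P,\Theta(0,Y))$, where $P$ is computed from the graph. The map $\Pi^\perp\Theta$ is injective on vertical vectors. So (4.5) shows that the continuous coefficient $a$ satisfies the Legendre–Hadamard condition.

Suppose $\mathcal N\in L^t_{\rm loc}(U)$ with $t\ge n$, and put $q=\lambda t/k$. On a ball $U'\Subset U$, for $1\le j<k$,
$$|D^{j+1}u|\le C+CI_1(1_{U'}\mathcal N^{j+1})\in L^{\lambda t/j}.$$
Hence $b_k\in L^q(U')$. For $0\le j<k$ and $\varphi\in C_c^\infty(U')$, Lemma 5 gives
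$$\Big|\int b_j\cdot D^{j+1}\varphi\Big|\le C\int I_{k-j}(1_{U'}\mathcal N^{n-j})\,|D^{k+1}\varphi|\le C\|D^{k+1}\varphi\|_{q'} .$$
The term with $b$ is bounded in the same way, using $|\varphi|\le CI_k|D^k\varphi|$. So the right side of (6.1) lies in $W^{-k-1,q}_{\rm loc}$.

Interior $L^q$ regularity for Legendre–Hadamard systems with continuous coefficients [DK] gives $u\in W^{k+1,q}_{\rm loc}$. Thus $\mathcal N\in L^{\lambda t}_{\rm loc}$. Iterating from $t=n$, we obtain $u\in W^{k+1,q}_{\rm loc}$ for every finite $q$.

Now suppose $u\in W^{l,q}_{\rm loc}$ for all finite $q$, where $l\ge k+1$. Then $a,b_k\in W^{l-k,q}_{\rm loc}$ and $b,b_j\in W^{l-k-1,q}_{\rm loc}$ for all finite $q$. Difference quotients and the same linear theory give $u\in W^{l+1,q}_{\rm loc}$ for all finite $q$. Hence $u$ is smooth. For analytic data it is analytic by Morrey's theorem [Mo]. ∎

### Part 2

Put $W=|H|^{n-2}H$ and $a^{ij}=n\sqrt{\det g}\,g^{ij}$. Since $H=g^{ij}\Pi^\perp\partial_{ij}\Phi$, criticality of the graph reads
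$$\int a^{ij}W\cdot\partial_{ij}\xi=\int b\cdot D\xi\qquad\text{for }\xi\in C_c^\infty(U,\mathbb R^m). \tag{6.2}$$
Here $b$ is bilinear in $(W,D^2u)$, with coefficients smooth in $Du$. Writing $H=(H',H'')\in\mathbb R^n\times\mathbb R^{m-n}$, we also have
$$g^{ij}\partial_{ij}u=H''-(Du)H'. \tag{6.3}$$

Suppose $\mathcal N=1+|D^2u|\in L^t_{\rm loc}$ with $t\ge n$. Put $q_0=t/(n-1)$ and $q=\lambda q_0$. Since $|b|\le C\mathcal N^n$, Lemma 5 bounds the right side of (6.2) by $C\|D^2\xi\|_{q'}$ on any ball $U'\Subset U$.

Given $\omega\in C_c^\infty(U')$, solve $a^{ij}\partial_{ij}v=\omega$ in $U'$ with zero boundary values. Then $v\in C^{2,\alpha}$ and $\|v\|_{W^{2,q'}}\le C\|\omega\|_{q'}$. Test (6.2) with $\zeta v$, where $\zeta$ is a cutoff function. This gives
$$\Big|\int\zeta W\cdot\omega\Big|\le C\|\omega\|_{q'}+C\|W\|_{q_0}\|v\|_{W^{1,q_0'}}\le C\|\omega\|_{q'},$$
because $1/q_0-1/q\le1/n$. So $W\in L^q_{\rm loc}$ and $H\in L^{\lambda t}_{\rm loc}$. By (6.3), $D^2u\in L^{\lambda t}_{\rm loc}$. Iterating, $u\in W^{2,q}_{\rm loc}$ for every finite $q$.

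We can now rewrite (6.2) as
$$\int W\cdot\partial_i(a^{ij}\partial_j\xi)=\int\tilde b\cdot D\xi, \tag{6.4}$$
with $\tilde b$ of the same form as $b$. Solve $\partial_i(a^{ij}\partial_jv)=\operatorname{div}\omega$ in $U'$ with zero boundary values. The solution is in $W^{2,r}$ for every finite $r$, and $\|v\|_{W^{1,q'}}\le C\|\omega\|_{q'}$. Testing (6.4) with $\zeta v$ gives
$$\Big|\int\zeta W\cdot\operatorname{div}\omega\Big|\le C\|\omega\|_{q'}.$$
Hence $W\in W^{1,q}_{\rm loc}$ for every finite $q$.

Thus $W$ and $H$ are Hölder continuous. By Schauder theory for (6.3), so are $D^2u$ and $\tilde b$. Schauder theory for (6.4) then gives $W\in C^1$. Therefore
$$H=|W|^{-\frac{n-2}{n-1}}W\in C^{0,1/(n-1)}_{\rm loc},$$
and (6.3) gives $u\in C^{2,1/(n-1)}_{\rm loc}$.

*Optimality.* We use the loss of regularity of $p$-elasticae at inflection points; compare [MY]. Solve
$$nw''+(n-1)|w|^{2/(n-1)}w=0,\qquad w(0)=0,\quad w'(0)=1.$$
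Let $\gamma$ be a unit-speed plane curve with curvature $h=\operatorname{sgn}(w)|w|^{1/(n-1)}$ and Frenet frame $(\tau,\nu)$. For the cylinder $\Phi(x)=(\gamma(x_1),x_2,\dots,x_n,0,\dots,0)$, the first variation of $\int|H|^n$ is
$$\int\Big(nw\,\nu\cdot\Delta\xi-2n|h|^n\tau\cdot\partial_1\xi+|h|^nD\Phi\cdot D\xi\Big)=-\int\big(nw'\nu+(n-1)|h|^n\tau\big)\cdot\partial_1\xi .$$
The vector in the last bracket is constant, by the equation for $w$ and the identity $(n-1)(|h|^n)'=nhw'$. So $\Phi$ is critical. Near $x_1=0$ we have $|H|\sim|x_1|^{1/(n-1)}$, so the cylinder is not $C^{2,\beta}$ for any $\beta>1/(n-1)$. ∎
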